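\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rr}{\varrho}
\newcommand{\data}{\textnormal{\texttt{data}}}
\newcommand{\nr}[1]{\lVert #1\rVert}
\newcommand{\dn}[1]{[\![#1]\!]}
\DeclareMathOperator{\diver}{div}
\newcommand{\loc}{\mathrm{loc}}

\title[Time-fractional $p$-Laplacian systems]{Gradient regularity for time-fractional $p$-Laplacian systems with irregular coefficients}
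\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R11, 35K92, 35B65}
\keywords{Regularity, time-fractional diffusion, $p$-Laplacian systems, Moser iteration}

\begin{document}

\begin{abstract}
We prove that bounded weak solutions of the time-fractional $p$-Laplacian system have a locally H\"older continuous gradient, for every $p>1$ and every order $\alpha\in(0,1)$. The result allows Orlicz growth and coefficients that are measurable in time and Sobolev-differentiable in space.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}
We study the system
\begin{equation}\label{eq}
\partial_t^{\alpha}(u-u_0)-\diver\big(b(x,t)\,a(|Du|)Du\big)=f\quad\mbox{in }\ \Omega_T,
\end{equation}
where $u\colon\Omega_T\to\R^N$, $u_0$ is the initial datum, and $\partial_t^\alpha$ is the Riemann--Liouville derivative of order $\alpha\in(0,1)$. The model case is the time-fractional $p$-Laplacian
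\begin{equation}\label{model}
\partial_t^{\alpha}(u-u_0)-\diver(|Du|^{p-2}Du)=0,\qquad 1<p<\infty .
\end{equation}
The coefficient $b$ is only measurable in time, while $Db$, $f$ and $u_0$ are integrable in space with a power $d>n$. For $\alpha=1$, the H\"older continuity of the gradient of solutions to \eqref{model} is the classical theorem of DiBenedetto and Friedman \cite{dbf}. We show that it remains true in the presence of memory. The first step is a gradient bound.

\begin{theorem}\label{t1}
Assume \eqref{aa} and \eqref{bb}, and let $u$ be a weak solution of \eqref{eq} such that
\begin{equation}\label{bdd}
u\in L^\infty_{\loc}(\Omega_T)\cap L^1(0,T;L^d(\Omega)).
\end{equation}
Then $Du\in L^\infty_{\loc}(\Omega_T)$, and $u$ is locally $\alpha/2$-H\"older continuous in time. For every cylinder $Q_\rr\Subset\Omega_T$ with $\rr\le1$,
\begin{equation}\label{est}
\nr{Du}_{L^\infty(Q_{\rr/4})}\le\frac{c}{\rr^{m}}\Big[1+\nr{u}_{L^\infty(Q_\rr)}+\nr{u}_{L^1_tL^d_x}+\nr{u_0}_{L^d}+\big\||f|+|Db|\big\|_{L^\infty_tL^d_x}\Big]^{m},
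\end{equation}
where $c$ and $m$ depend only on $\data$.
\end{theorem}

\begin{theorem}\label{t2}
Under the assumptions of Theorem \ref{t1}, $Du$ is locally H\"older continuous in $\Omega_T$, jointly in space and time, with an exponent depending only on $\data$.
\end{theorem}

The notation and the assumptions are explained in Sections \ref{not}--\ref{ma}. Condition \eqref{bdd} holds for every bounded solution. The local boundedness cannot be dropped, and $d>n$ cannot be relaxed to $d=n$; see Remarks \ref{r1} and \ref{r2}. Besides \eqref{model}, the theorems cover systems with unbalanced growth such as
\[
\partial_t^\alpha(u-u_0)-\diver\big(b(x,t)(|Du|^{p-2}+|Du|^{q-2})Du\big)=f,\qquad 1<p\le q<\infty,
\]
with no restriction on $q-p$. As far as we know, both theorems are new even for the scalar equation \eqref{model}, for each $p\ne2$.

We now describe the earlier work. For $\alpha=1$, gradient regularity rests on the structure found by Uhlenbeck \cite{uh} in the elliptic case. It was established in \cite{dbf} and, for bounded solutions with $p$ close to $1$, by Choe \cite{ch}. Systems with Orlicz growth are treated in \cite{oss}, and recent Schauder estimates can be found in \cite{an,bdgls}. Gradient bounds under $(p,q)$-growth are due to B\"ogelein, Duzaar and Marcellini \cite{bdm} and, for Sobolev-differentiable coefficients, to De Filippis \cite{df}.

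For $\alpha<1$, Zacher \cite{z2} proved the De Giorgi--Nash theorem for uniformly elliptic diffusion, and Allen, Caffarelli and Vasseur \cite{acv} proved its counterpart for nonlocal diffusion. Gradient $L^p$-estimates for linear equations are in \cite{dk}, and \cite{z3} surveys the subject. Memory does change the local theory: the parabolic Harnack inequality fails for $n\ge2$ already when $p=2$ \cite{dksz}. For \eqref{model}, existence is studied in \cite{ak,lrs}, and Vergara and Zacher proved boundedness \cite{vz1} and sharp decay rates \cite{vz2} for the scalar Cauchy--Dirichlet problem. These results give no pointwise information on the gradient.

The proof of Theorem \ref{t1} adapts the scheme of \cite{df}. There one differentiates a regularized equation, treats the $L^d$-derivative of the coefficients by H\"older's inequality, raises the integrability of the gradient by interpolation, and runs a Moser iteration that tolerates the loss of a fixed number of powers at each step. Such a loss occurs for \eqref{model} too, because the fractional derivative is linear and the diffusion is not. The additional difficulty is that the memory term contains $Du$ at all earlier times, where no estimate is available. We therefore never differentiate the remote past. At each step we move it to the right-hand side, where it plays the role of the $L^d$-coefficient of \cite{df}.

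For Theorem \ref{t2} we distinguish, as in \cite{dbf}, between a degenerate and a non-degenerate regime. The alternative comes from one logarithmic estimate in the spirit of Moser \cite{mo}, in which we keep the positive remainder of the nonlocal chain rule. The use of such remainders goes back to \cite{ccv,acv}. Here the remainder shows that if $|Du|$ is almost maximal on one time slice, then $Du$ is close to a fixed matrix at earlier times. In the non-degenerate regime, the usual excess decay at a single point does not control the memory. We run the iteration simultaneously at all points of a segment in the time direction.

\subsubsection*{Organization of the paper} Section \ref{pre} fixes the setting and collects the facts we need about the fractional derivative. Section \ref{high} gives higher integrability for regularized systems. Theorems \ref{t1} and \ref{t2} are proved in Sections \ref{mose} and \ref{hol}.

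\section{Preliminaries}\label{pre}
\subsection{Notation}\label{not}
Let $\Omega\subset\R^n$ be open and bounded, $n\ge2$, $N\ge1$ and $\Omega_T:=\Omega\times(0,T)$. The symbols $D$ and $\partial_k$ denote space derivatives, and $\R_-:=(-\infty,0)$. We use the cylinders
\[
Q_\rr(x_0,t_0):=B_\rr(x_0)\times(t_0-\rr^{2/\alpha},t_0),
\]
omitting the center when it is the origin or is clear from the context. The mean of $w$ over a set $Q$ is $(w)_Q$. For $Q=B\times I$ we put
\[
\OO(w;Q):=\big(|w-(w)_Q|^2\big)_Q^{1/2},\qquad \dn{w}_Q:=\nr{w}_{L^\infty(I;L^d(B))}.
\]
The past is measured with the weight $\omega(t):=(1+|t|)^{-1-\alpha}$. We write $L^r_\omega:=L^r(\R_-;\omega\,dt)$ and $L^r_\omega(B):=L^r(B\times\R_-;\omega\,dx\,dt)$. Integrals without further indication are over space and time. Unless stated otherwise, $c\ge1$ and $m\ge2$ denote constants that may change from line to line and depend only on
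\[
\data:=(n,N,\alpha,p,q,d,L).
\]

Let $\mathsf k_\alpha(t):=t_+^{\alpha-1}/\Gamma(\alpha)$ and $K(\tau):=\alpha\tau^{-1-\alpha}/\Gamma(1-\alpha)$. For $\varphi\in C_c^\infty(\R)$ set
\[
\D\varphi(t):=\int_0^\infty(\varphi(t)-\varphi(t-\tau))K(\tau)\,d\tau,\qquad
\D^*\varphi(t):=\int_0^\infty(\varphi(t)-\varphi(t+\tau))K(\tau)\,d\tau .
\]
The function $\D^*\varphi$ is $O(\omega)$, has integral zero, and vanishes to the right of the support of $\varphi$. By duality, $\D y$ is a distribution on $\R_-$ for every $y\in L^1_\omega$. If $y$ vanishes near $-\infty$, then $\D y=(\mathsf k_{1-\alpha}*y)'$ is the Riemann--Liouville derivative, and $y=\mathsf k_\alpha*\D y$.

\subsection{Main assumptions}\label{ma}
The function $a\in C^2(0,\infty)$ is positive and satisfies, for some $1<p\le q<\infty$ and $L\ge1$,
\begin{equation}\label{aa}
a(1)=1,\qquad p-2\le\frac{sa'(s)}{a(s)}\le q-2,\qquad s^2|a''(s)|\le La(s).
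\end{equation}
The other data are measurable and satisfy
\begin{equation}\label{bb}
L^{-1}\le b\le L,\qquad |Db|,|f|\in L^\infty(0,T;L^d(\Omega)),\qquad u_0\in L^d(\Omega),\qquad n<d<\infty.
\end{equation}
We write
\[
A(z):=a(|z|)z\quad(z\in\R^{N\times n}),\qquad G(s):=\int_0^sa(\tau)\tau\,d\tau,\qquad\gamma:=|f|+|Db|.
\]

\begin{definition}
A map $u\in L^1(\Omega_T)$ with $G(|Du|)\in L^1_{\loc}(\Omega_T)$ is a weak solution of \eqref{eq} if
\[
\int_{\Omega_T}\big[(u-u_0)\cdot\D^*\varphi+bA(Du)\cdot D\varphi\big]=\int_{\Omega_T}f\cdot\varphi\qquad\mbox{for all }\varphi\in C_c^\infty(\Omega_T,\R^N).
\]
\end{definition}
Equivalently, the extension of $u$ by $u_0$ to negative times solves $\D u-\diver(bA(Du))=f$ in $\Omega_T$.

\begin{remark}\label{r1}
Let $p>2/(1-\alpha)$ and $\nu:=\alpha/(p-2)$, so that $\nu+\alpha=(p-1)\nu<p\nu<1$. Then
\[
\D(t-1)_+^{-\nu}=\frac{\Gamma(1-\nu)}{\Gamma(1-\nu-\alpha)}(t-1)_+^{-(p-1)\nu},
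\]
and the $p$-Laplacian of $|x_1|^{p/(p-2)}$ is a positive multiple of $|x_1|^{p/(p-2)}$. Hence, for a suitable $C>0$,
\[
u(x,t)=C|x_1|^{p/(p-2)}(t-1)_+^{-\nu}
\]
is a weak solution of \eqref{model} in $B_1\times(0,2)$ with $u_0=0$. It belongs to $L^p(0,2;W^{1,\infty}(B_1))$, but neither $u$ nor $Du$ is locally bounded. This is the analogue of the examples of Giaquinta and Marcellini \cite{gi,ma} for unbalanced growth.
\end{remark}

\begin{remark}\label{r2}
Near the origin, $u=u_0=x_1\log\log(1/|x|)$ is a bounded stationary solution with $a\equiv b\equiv1$ and $f=-\Delta u\in L^n$. Its gradient is unbounded.
\end{remark}

From now on we assume $p\le2\le q$, as we may by enlarging the interval in \eqref{aa}. The function $a(s)s$ is increasing, $a(2s)$ is comparable to $a(s)$, and
\begin{equation}\label{ell}
s^{p-2}\le a(s)\le s^{q-2}\ \ \mbox{for }s\ge1,\qquad (p-1)a(|z|)\le\partial_zA(z)\le(q-1)a(|z|),
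\end{equation}
the latter in the sense of symmetric forms.

\subsection{Auxiliary results}
\subsubsection*{On the fractional derivative}
Let $Q=B\times(-S,0)$, with $B$ a ball. A \emph{cut-off} for $Q$ is a smooth $\eta\colon B\times(-\infty,0]\to[0,1]$ vanishing outside a compact subset of $B\times(-S,0]$. It need not vanish at $t=0$. Functions defined for $t<0$ are extended by zero to $t>0$.

We let $\HH(Q)$ be the set of $V\in L^2_\omega(B)$ such that, for every cut-off $\eta$,
\[
\eta V\in X(B):=H^{\alpha/2}(\R;L^2(B))\cap L^2(\R;W^{1,2}_0(B)).
\]
The subspace $\HH_c(Q)$ consists of the elements vanishing outside a compact subset of $B\times(-S,0]$. Since $\alpha/2<1/2$, indicators of half-lines are multipliers on $H^{\alpha/2}(\R)$ \cite[Chapter 1, Section 11]{lm}. In particular $\HH(Q)$ contains the constants. It is stable under Lipschitz maps and under products of bounded elements.

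For $V\in\HH(Q)$ and $\varphi\in\HH_c(Q)$ we define
\begin{equation}\label{form}
\E(V,\varphi):=\lim_{\eps\to0}\int_B\iint_{s<t-\eps}(V(x,t)-V(x,s))\cdot\varphi(x,t)K(t-s)\,ds\,dt\,dx .
\end{equation}
To see that the limit exists, split $V=\eta V+(1-\eta)V$ with $\eta=1$ near the support of $\varphi$. The second part gives an absolutely convergent integral. For the first we use Plancherel's theorem: the multipliers $\int_\eps^\infty(1-e^{-i\nu\tau})K(\tau)\,d\tau$ are bounded by $c|\nu|^\alpha$ and converge to $(i\nu)^\alpha$. The same argument shows that $\E$ is a bounded bilinear form on $H^{\alpha/2}(\R;L^2(B))$, with
\begin{equation}\label{coer}
\E(w,w)=\cos(\alpha\pi/2)\nr{w}^2_{\dot H^{\alpha/2}(\R;L^2(B))}.
\end{equation}

The second inequality below is a form of the well-known fundamental identity for such operators; see \cite{z1}.

\begin{lemma}\label{chain}
Let $V\in\HH(Q)$, let $\eta$ be a cut-off, and put $c_\eta:=c(1+\nr{\partial_t\eta}_{L^\infty})$, where $c$ depends on $\alpha$ and on an upper bound for $S$. Then
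\begin{equation}\label{comm}
\E(V,\eta^2V)\ge\E(\eta V,\eta V)-c_\eta\nr{V}^2_{L^2_\omega(B)}.
\end{equation}
If $\Phi\ge0$ is convex with Lipschitz gradient and $\mathcal B(z',z):=\Phi(z')-\Phi(z)-\partial_z\Phi(z)\cdot(z'-z)$, then
\begin{equation}\label{breg}
\E(V,\eta^2\partial_z\Phi(V))\ge\int_B\iint_{s<t<0}\eta^2(t)\,\mathcal B(V(s),V(t))K(t-s)-c_\eta\nr{\Phi(V)}_{L^1_\omega(B)}.
\end{equation}
\end{lemma}
\begin{proof}
The integrands defining the two forms in \eqref{comm} differ by $\eta(t)(\eta(t)-\eta(s))V(t)\cdot V(s)K(t-s)$. For $t-s<1$ we have $|\eta(t)-\eta(s)|K(t-s)\le c_\eta(t-s)^{-\alpha}$ and use Young's inequality for convolutions. For $t-s\ge1$ and $t>-S$ we have $K(t-s)\le c\,\omega(s)$ and use the Cauchy--Schwarz inequality.

For \eqref{breg}, write $\partial_z\Phi(z)\cdot(z-z')=\mathcal B(z',z)+\Phi(z)-\Phi(z')$ and apply
\begin{equation}\label{fub}
\iint_{s<t-\eps}(\phi(t)-\phi(s))\psi(t)K(t-s)\,ds\,dt=\int_{\R_-}\phi(s)\int_\eps^\infty(\psi(s)-\psi(s+\tau))K(\tau)\,d\tau\,ds
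\end{equation}
with $\phi=\Phi(V)$ and $\psi=\eta^2$. The inner integral on the right is at least $-c_\eta\omega(s)$, because the range $s+\tau>0$ gives a non-negative contribution.
\end{proof}

We shall often modify the past. Suppose that $V,\hat V\in\HH(Q)$ agree for $t>-S'$, where $S'>S$. By \eqref{form},
\begin{equation}\label{past}
\E(\hat V,\varphi)=\E(V,\varphi)+\int\mathcal T\cdot\varphi,\qquad \mathcal T(x,t):=\int_{-\infty}^{-S'}(V-\hat V)(x,s)K(t-s)\,ds .
\end{equation}
If $1/2\le r<R\le1$, $r':=(r+R)/2$ and $\hat V=V\mathbf 1_{\{t>-R^{2/\alpha}\}}$, then Minkowski's inequality gives
\begin{equation}\label{tail}
\dn{\mathcal T}_{Q_{r'}}\le c(R-r)^{-2}\nr{V}_{L^d_\omega(B_1)}.
\end{equation}

The next lemma concerns functions of time only.

\begin{lemma}\label{oned}
Let $y\in L^1_\omega$.
\begin{itemize}
\item[(i)] Let $0<S'<S\le1$, $1\le r\le\infty$ and $1/r_*:=\max\{1/r-\alpha/2,0\}$. Then
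\[
\nr{y}_{L^{r_*}(-S',0)}\le c(\alpha,S,S')\big(\nr{y}_{L^r(-S,0)}+\nr{\D y}_{L^r(-S,0)}+\nr{y}_{L^1_\omega}\big).
\]
For $r=\infty$, the right-hand side also bounds the norm of $y$ in $C^{0,\alpha}([-S',0])$.
\item[(ii)] If $y,\D y\in L^2_\omega$, then $\int_{\R_-}y\cdot\D y\,\omega\,dt\ge-c\nr{y}^2_{L^2_\omega}$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Take a smooth $\zeta$ that vanishes in a neighborhood of $(-\infty,-S]$ and equals $1$ on $[-S',0]$. On $\R_-$ we have
\[
\D(\zeta y)(t)=\zeta(t)\D y(t)+\int_{-\infty}^t(\zeta(t)-\zeta(s))y(s)K(t-s)\,ds .
\]
This function vanishes for $t<-S$. Splitting the integral as in Lemma \ref{chain} bounds its $L^r$-norm by the right-hand side in (i). Now use $\zeta y=\mathsf k_\alpha*\D(\zeta y)$, Young's inequality, and the bound $\nr{\mathsf k_\alpha(\cdot+\tau)-\mathsf k_\alpha}_{L^1(\R)}\le c|\tau|^\alpha$.

(ii) Mollification over past times commutes with $\D$ and converges in $L^2_\omega$, so we may assume $y'\in L^2_\omega$. The integrals defining $\D y$, truncated to $\tau>\eps$, then converge in $L^2_\omega$. We use $2y(t)\cdot(y(t)-y(s))\ge|y(t)|^2-|y(s)|^2$ and \eqref{fub} with $\psi=\omega\mathbf 1_{\R_-}$. The inner integral is again at least $-c\,\omega(s)$. Indeed, for $\tau\le(1+|s|)/2$ we have $\psi(s+\tau)-\psi(s)\le c\tau\omega(s)/(1+|s|)$. For larger $\tau$ we have $K(\tau)\le c\,\omega(s)$, and $\psi$ is integrable.
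\end{proof}

\subsubsection*{Tools for the iteration}
Define $\chi>1$ by $1/\chi=1-\alpha/(1+n\alpha)$. H\"older's inequality gives, for every measurable $w$ on $Q_1$,
\begin{equation}\label{mixed}
\nr{w}^2_{L^{2\chi}}\le\nr{w}^2_{L^{2/(1-\alpha)}_tL^2_x}+\nr{w}^2_{L^2_tL^{2n/(n-1)}_x}.
\end{equation}
For $w\in\HH_c(Q_1)$, the Sobolev inequalities in time and in space, together with \eqref{coer}, give
\begin{equation}\label{sob}
\nr{w}^2_{L^{2/(1-\alpha)}_tL^2_x}\le c\,\E(w,w),\qquad\nr{w}^2_{L^2_tL^{2n/(n-1)}_x}\le c\int|Dw|^2 .
\end{equation}
The H\"older and Gagliardo--Nirenberg inequalities on time slices give, for every $\delta>0$,
\begin{equation}\label{abs}
\int\gamma^2|w|^2\le\delta\int|Dw|^2+c\,\delta^{-\frac n{d-n}}\dn{\gamma}^{\frac{2d}{d-n}}\int|w|^2,
\end{equation}
where $\dn\gamma$ is taken over any cylinder outside which $w$ vanishes. We also recall \cite[Lemma 6.1]{giu}.

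\begin{lemma}\label{iter}
Let $\mathcal Z\ge0$ be bounded on $[r_0,r_1]$, and assume $\mathcal Z(r)\le\frac12\mathcal Z(R)+C(R-r)^{-m}$ whenever $r_0\le r<R\le r_1$. Then $\mathcal Z(r_0)\le c(m)C(r_1-r_0)^{-m}$.
\end{lemma}

\section{Higher integrability for non-degenerate systems}\label{high}
All our a priori estimates are proved in the following class.

\begin{definition}\label{reg}
Let $Q=B\times(-S,0)$. Let $a$ satisfy \eqref{aa}, let $L^{-1}\le b\le L$ and $\dn\gamma_Q<\infty$, and suppose in addition that
\begin{equation}\label{qual}
a(|\cdot|)\in C^2(\R^{N\times n}),\qquad0<\inf a\le\sup a<\infty,\qquad Db\in L^\infty(Q).
\end{equation}
A regular solution in $Q$ is a map $v\in\HH(Q)$ with $Dv\in L^2_\omega(B)$ such that
\begin{equation}\label{wf}
\E(v,\varphi)+\int bA(Dv)\cdot D\varphi=\int f\cdot\varphi\qquad\mbox{for all }\varphi\in\HH_c(Q).
\end{equation}
\end{definition}

The constants denoted by $c$ never depend on the bounds in \eqref{qual}. Since \eqref{form} only looks backward in time, a regular solution remains one, after a translation, in every subcylinder, including those with an earlier final time. We write $h:=|Dv|$ throughout.

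\begin{proposition}\label{p1}
Let $v$ be a regular solution in $Q_1$ with $\M:=1+\dn\gamma_{Q_1}+\nr{v}_{L^d_\omega(B_1)}<\infty$. For every $\kappa\ge2$ there are $c,m$, depending on $\data$ and $\kappa$, such that
\[
\int_{Q_{3/4}}|Dv|^\kappa\le c\big(\M+\nr{v}_{L^m(Q_1)}\big)^m .
\]
\end{proposition}
The proof takes four steps. The first applies to a regular solution in any cylinder $Q$.

\subsubsection*{Step 1: The differentiated system}
Let $V$ be a difference quotient of $v$ in the direction $x_k$. Test the system satisfied by $V$ with $\eta^2V$, and move the difference quotient from $f$ to the test function. By \eqref{comm}, \eqref{ell} and \eqref{qual},
\[
\E(\eta V,\eta V)+\int\eta^2|DV|^2\le C\big(\nr{Dv}^2_{L^2_\omega(B)}+\nr{f}^2_{L^2(Q)}\big),
\]
with $C$ independent of the increment. Passing to the weak limit, we find that $Dv\in\HH(Q)$ and
\begin{equation}\label{diff}
\E(\partial_kv,\varphi)+\int\partial_k[bA(Dv)]\cdot D\varphi=-\int f\cdot\partial_k\varphi\qquad\mbox{for all }\varphi\in\HH_c(Q).
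\end{equation}

Call $g\colon[0,\infty)\to[0,\infty)$ \emph{admissible} if it is continuous, piecewise $C^1$, non-decreasing and zero near $0$, and if $g(s)+sg'(s)$ is bounded. Then
\[
\Phi(z):=\int_0^{|z|}g(s)s\,ds
\]
is convex, and its gradient $g(|z|)z$ is Lipschitz. Below, $a$, $g$ and $g'$ are evaluated at $h$, and repeated indices are summed. On $\{h>0\}$ we have Uhlenbeck's identity
\[
\partial_k[a\,\partial_iv]\cdot\partial_kv=ah\,\mathbb M_{ik}\partial_kh,\qquad \mathbb M_{ik}:=\delta_{ik}+\frac{ha'}{a}\,\frac{\partial_iv\cdot\partial_kv}{h^2}.
\]
The matrix $(\partial_iv\cdot\partial_kv)/h^2$ is non-negative with trace one, so $p-1\le\mathbb M\le q-1$. Together with \eqref{ell}, this gives
\begin{equation}\label{uhl}
\partial_k[A(Dv)]\cdot D[g\,\partial_kv]\ge(p-1)\mathcal G,\qquad\mathcal G:=a\big(g|D^2v|^2+hg'|Dh|^2\big).
\end{equation}

We test \eqref{diff} with $\psi g\,\partial_kv$ and sum over $k$. Here $\psi$ is the square of a cut-off or, when $h$ is bounded, any bounded non-negative element of $\HH_c(Q)$. Put $\tilde\gamma:=|f|+|Db|ah$. The terms containing $f$ and $Db$ are bounded by
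\[
c\tilde\gamma\big[\psi(g|D^2v|+hg'|Dh|)+gh|D\psi|\big].
\]
Since $D[\Phi(Dv)]=gh\,Dh$, Young's inequality yields
\begin{equation}\label{key}
\E(Dv,\psi gDv)+\frac1c\int\psi\,\mathcal G+\int ba\,\mathbb MD[\Phi(Dv)]\cdot D\psi\le c\int\Big[\psi\tilde\gamma^2\,\frac{g+hg'}a+\tilde\gamma gh|D\psi|\Big].
\end{equation}

\subsubsection*{Step 2: Caccioppoli inequality}
Fix $\beta\ge1$ and $1/2\le r<R\le1$, and let $r':=(r+R)/2$. Let $\eta$ be a cut-off for $Q_{r'}$ with $\eta=1$ on $Q_r$ and $|D\eta|+|\partial_t\eta|\le c/(R-r)$. In this step we replace $v$ by zero for $t<-R^{2/\alpha}$. By \eqref{past} and \eqref{tail}, the new map is a regular solution in $Q_{r'}$, with a new right-hand side for which
\begin{equation}\label{newg}
\dn\gamma_{Q_{r'}}\le c\M(R-r)^{-2}.
\end{equation}

For $l>2$, let $Y(s):=(s-1)_+^\beta$ on $[0,l]$, continued by its tangent line for $s>l$. Put
\[
g(s):=\frac{2Y(s)Y'(s)}s,\qquad\Theta(s):=a(\bar s)^{1/2}Y(\bar s),\qquad\bar s:=\max\{s,2\}.
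\]
For $s\ge2$ we have $Y\le sY'\le2\beta Y$ and $0\le sg'\le4\beta g$. On $[1,2]$ we have $g'\ge0$ and $g+sg'\le c\beta^2$. Hence $g$ is admissible and, uniformly in $l$,
\begin{equation}\label{theta}
a(s)s^2(g+sg')\le c\beta^2\Theta^2,\qquad(\Theta')^2\le c\beta\,a(s)g .
\end{equation}
By convexity, $g(|z|)z\cdot(z-z')\ge2Y(|z|)(Y(|z|)-Y(|z'|))$. Therefore
\[
\E(Dv,\eta^2gDv)\ge2\E(Y(h),\eta^2Y(h)).
\]
On $\{h\ge1\}$ we have $ah\ge1$, so $\tilde\gamma\le\gamma ah$. Take $\psi=\eta^2$ in \eqref{key}, and use $|Dh|\le|D^2v|$, Young's inequality, \eqref{theta} and \eqref{comm}. We obtain
\[
\E(\eta Y,\eta Y)+\int\eta^2ag|D^2v|^2\le c\beta^2\int\gamma^2(\eta\Theta)^2+\frac{c\beta^2}{(R-r)^2}\int_{Q_R}(Y^2+\Theta^2).
\]
By \eqref{theta}, $|D(\eta\Theta)|^2\le c\beta\eta^2ag|D^2v|^2+2\Theta^2|D\eta|^2$. The term containing $\gamma$ can thus be absorbed by means of \eqref{abs}, with $\delta$ a small multiple of $\beta^{-3}$. In view of \eqref{newg},
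\begin{equation}\label{cacc}
\E(\eta Y,\eta Y)+\int|D(\eta\Theta)|^2+\int\eta^2ag|D^2v|^2\le c\Big(\frac{\M\beta}{R-r}\Big)^m\int_{Q_R}(Y^2+\Theta^2).
\end{equation}

\subsubsection*{Step 3: A reverse H\"older inequality with loss}
Set $P:=\max\{h-1,1\}$. We apply \eqref{sob} to the first two terms in \eqref{cacc} and let $l\to\infty$, using Fatou's lemma. In the limit, $Y\le P^\beta\le1+Y$, the function $\Theta^2$ is comparable to $a(P)P^{2\beta}$, and $g\ge P^{2\beta-2}$ on $\{h>2\}$. Applying \eqref{mixed} to $\eta\min\{1,a(P)\}^{1/2}P^\beta$ gives
\begin{multline}\label{rh0}
\Big(\int_{Q_r}\big[\min\{1,a(P)\}P^{2\beta}\big]^\chi\Big)^{1/\chi}+\int_{\{h>2\}}\eta^2a(P)P^{2\beta-2}|D^2v|^2\\
\le c\Big(\frac{\M\beta}{R-r}\Big)^m\int_{Q_R}(1+a(P))P^{2\beta}.
\end{multline}
By \eqref{qual}, $a$ is bounded above and below. Taking $\beta=1,\chi,\chi^2,\dots$ therefore shows, qualitatively, that every power of $P$ is integrable on $Q_r$ for $r<1$. By \eqref{ell} we also have the uniform estimate
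\begin{equation}\label{rh}
\Big(\int_{Q_r}P^{\chi(2\beta+p-2)}\Big)^{1/\chi}\le c\Big(\frac{\M\beta}{R-r}\Big)^m\int_{Q_R}P^{2\beta+q-2}.
\end{equation}
In general this improves the integrability only for large $\beta$. The last step provides a starting point.

\subsubsection*{Step 4: Interpolation}
We fix $\beta:=\kappa/2$ and allow the constants to depend on $\kappa$. Let $\varpi(s):=a(s)(s-2)_+s^{2\beta-2}$. As in \cite{ch}, we integrate by parts against the solution:
\begin{align*}
\int\eta^2\varpi(h)|Dv|^2&=-\int v\cdot\diver\big(\eta^2\varpi(h)Dv\big)\\
&\le c\int_{\{h>2\}}|v|\,a(P)\big[\eta^2P^{2\beta-1}|D^2v|+\eta|D\eta|P^{2\beta}\big].
\end{align*}
Young's inequality and \eqref{rh0} give, for $3/4\le r<R\le7/8$,
\[
\mathcal Z(r):=\int_{Q_r}a(P)P^{2\beta+1}\le\int_{Q_R}\Xi\,(1+a(P))P^{2\beta},\qquad\Xi:=c\Big(\frac\M{R-r}\Big)^m+c|v|^2 .
\]
By \eqref{ell}, $(1+a(P))P^{2\beta}\le2P^{1-p}a(P)P^{2\beta+1}$. The set where $4\Xi\le P^{p-1}$ thus contributes at most $\mathcal Z(R)/2$. On its complement, the integrand is bounded by a constant times a fixed power of $\Xi$. After enlarging $m$ we get
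\[
\mathcal Z(r)\le\tfrac12\mathcal Z(R)+c(R-r)^{-m}\big(\M+\nr v_{L^m(Q_1)}\big)^m .
\]
The function $\mathcal Z$ is bounded by Step 3, so Lemma \ref{iter} applies. Since $a(P)P\ge1$ and $h\le2P$, Proposition \ref{p1} follows. \qed

\section{Gradient bounds}\label{mose}
\subsection{Uniform $L^\infty$-estimates}
\begin{proposition}\label{p2}
With $v$ and $\M$ as in Proposition \ref{p1},
\[
\nr{Dv}_{L^\infty(Q_{1/2})}\le c\big(\M+\nr v_{L^m(Q_1)}\big)^m .
\]
\end{proposition}
\begin{proof}
As in \cite[Section 4.1]{df}, the exponents follow an affine recursion. Put
\[
\kappa_i:=\frac{\chi(q-p)}{\chi-1}+q\chi^i,\qquad r_i:=\frac12+2^{-i-2},\qquad I_i:=\int_{Q_{r_i}}P^{\kappa_i}.
\]
Then $\kappa_{i+1}=\chi(\kappa_i-q+p)$. We use \eqref{rh} with $2\beta=\kappa_i-q+2$, so that $1\le\beta\le c\chi^i$, and find
\[
I_{i+1}^{1/\chi}\le c^{i+1}\M^mI_i .
\]
Iteration gives $I_i^{1/\chi^i}\le c\M^mI_0$. Since $\kappa_i/\chi^i\to q$, we conclude that $\nr P^q_{L^\infty(Q_{1/2})}\le c\M^mI_0$. Finally, $I_0$ is bounded by Proposition \ref{p1} with $\kappa=\kappa_0$.
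\end{proof}

\subsection{Approximating problems}\label{app}
Let $u$ and $Q_\rr$ be as in Theorem \ref{t1}, with $u$ extended by $u_0$ to negative times. The change of variables
\begin{equation}\label{scal}
u\mapsto r^{-1}u(x_0+rx,t_0+r^{2/\alpha}t)
\end{equation}
preserves the system and the function $a$. It multiplies $\dn\gamma$, taken over corresponding cylinders, by $r^{1-n/d}$. With $r=\rr/2$ we reduce to the case $Q_\rr=Q_2$, and all the norms in \eqref{est} change by powers of $\rr$.

The map $U:=u\mathbf 1_{Q_2}$ is bounded and solves
\begin{equation}\label{UU}
\D U-\diver(bA(DU))=F:=f+\int_{-\infty}^{-2^{2/\alpha}}u(\cdot,s)K(t-s)\,ds\quad\mbox{in }Q_{3/2}.
\end{equation}
By \eqref{bdd} and Minkowski's inequality, $\dn F_{Q_{3/2}}$ is bounded by a quantity of the form on the right-hand side of \eqref{est}.

\begin{proposition}\label{p3}
There are regular solutions $v_j$ in $Q_1$, with data $a_j,b_j,f_j$, such that $v_j\to U$ in $L^\kappa(B_1\times\R_-)$ for every $1\le\kappa<\infty$. The functions $a_j$ satisfy \eqref{aa} with the same $p,q$ and with $L$ replaced by $c(p,q,L)$. Moreover $L^{-1}\le b_j\le L$ and $\dn{\gamma_j}_{Q_1}\le\dn F_{Q_{3/2}}+\dn{Db}_{Q_{3/2}}$.
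\end{proposition}
\begin{proof}
\emph{Construction.} For $k\ge1$ set
\[
a^k(s):=a(\vartheta_k(s)),\qquad\vartheta_k(s):=\Big(\frac{k^{-2}+s^2}{1+k^{-2}s^2}\Big)^{1/2}.
\]
We have $\vartheta_k(1)=1$, $1/k\le\vartheta_k\le k$, $0\le s\vartheta_k'\le\vartheta_k$ and $s^2|\vartheta_k''|\le c\vartheta_k$. So $a^k$ satisfies \eqref{aa} uniformly, as well as the conditions on $a$ in \eqref{qual}. The corresponding $A^k$, $G_k$ and the Young conjugates $G_k^*$ converge locally uniformly to $A$, $G$ and $G^*$. All these Young functions are doubling, with constants depending only on $p$ and $q$.

A subscript $\eps$ denotes mollification in space and over past times. For small $\eps$, \eqref{UU} gives
\begin{equation}\label{moll}
\D U_\eps-\diver(bA(DU))_\eps=F_\eps\quad\mbox{pointwise in }Q_1 .
\end{equation}
By the doubling property and Vitali's theorem, $DU_\eps\to DU$ in $L^G(Q_1)$, and both $(bA(DU))_\eps$ and $b_\eps A(DU_\eps)$ converge to $bA(DU)$ in $L^{G^*}(Q_1)$. Fix $\eps=\eps_j\to0$. For each $j$ the mollified functions are bounded, so we can choose $k=k_j$ so large that
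\begin{equation}\label{choice}
\int_{Q_1}\big[G_k(|DU_\eps|)+G_k^*(|(bA(DU))_\eps|)\big]\le C,\qquad\int_{Q_1}G_k^*(|\mathcal R_j|)\to0,
\end{equation}
where $\mathcal R_j:=(bA(DU))_\eps-b_\eps A^k(DU_\eps)$. Here and below, $C$ is independent of $j$.

Let $\mathcal V:=\{w\in X(B_1):w=0\mbox{ for }t\notin(-1,0)\}$. We seek $v_j=U_\eps+w_j$ on $B_1\times\R_-$, with $w_j\in\mathcal V$, such that
\begin{equation}\label{appr}
\E(v_j,\varphi)+\int b_\eps A^k(Dv_j)\cdot D\varphi=\int F_\eps\cdot\varphi\qquad\mbox{for all }\varphi\in\mathcal V.
\end{equation}
By \eqref{coer} and \eqref{qual}, the left-hand side defines a Lipschitz, strongly monotone operator from the Hilbert space $\mathcal V$ to its dual. Such an operator is bijective. Hence $v_j$ exists, and it is a regular solution with the stated bounds on its data.

\emph{Convergence in $L^2$.} Subtracting \eqref{moll} from \eqref{appr} and testing with $w_j$, we get
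\[
\E(w_j,w_j)+\int b_\eps\big(A^k(Dv_j)-A^k(DU_\eps)\big)\cdot Dw_j=\int\mathcal R_j\cdot Dw_j .
\]
Both terms on the left are non-negative. Since $A^k(z)\cdot z\ge G_k(|z|)$ and $G_k^*(|A^k(z)|)\le cG_k(|z|)$, Young's inequality and \eqref{choice} first give $\int G_k(|Dw_j|)\le C$. A second application gives, for every $\delta>0$,
\[
\E(w_j,w_j)\le C\delta+C(\delta)\int_{Q_1}G_k^*(|\mathcal R_j|).
\]
Thus $\E(w_j,w_j)\to0$, and the Sobolev inequality in time shows that $w_j\to0$ in $L^2(Q_1)$.

\emph{Bounds in $L^\kappa$.} Let $M:=\nr U_{L^\infty}$, $\kappa\ge p/(p-1)$, $l>0$ and $\varsigma:=\min\{(|v_j|-M)_+,l\}$. Then $\varphi:=\varsigma^\kappa v_j$ belongs to $\mathcal V$. It equals $\partial_z\Psi(v_j)$ for a convex function $\Psi$ that vanishes on $\{|z|\le M\}$ and satisfies $\Psi(v_j)\ge\varsigma^{\kappa+2}/(\kappa+2)$. Convexity and \eqref{fub} with $\psi=\mathbf 1_{\R_-}$ yield
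\[
\E(v_j,\varphi)\ge c^{-1}\int_{Q_1}\Psi(v_j).
\]
Moreover $A^k(Dv_j)\cdot D\varphi\ge\varsigma^\kappa(|Dv_j|^p-1)$. As $d>n$, the Newtonian potential on each time slice gives $F_\eps=\diver\mathbf F$ in $Q_1$ with $|\mathbf F|\le C$. Hence
\[
\Big|\int F_\eps\cdot\varphi\Big|\le C\int\varsigma^{\kappa-1}(1+\varsigma)|Dv_j|\le\frac1L\int\varsigma^\kappa|Dv_j|^p+C\int_{Q_1}(1+\varsigma)^\kappa .
\]
So \eqref{appr} gives $\int\varsigma^{\kappa+2}\le C\int_{Q_1}(1+\varsigma)^\kappa$, with $C$ independent of $l$ and $j$. It follows that $v_j$ is bounded in every $L^\kappa(Q_1)$. Interpolation with the convergence in $L^2$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}
We apply Proposition \ref{p2} to $v_j$ and let $j\to\infty$. By Proposition \ref{p3} and weak$^*$ lower semicontinuity,
\[
\nr{Du}_{L^\infty(Q_{1/2})}\le\limsup_{j\to\infty}\nr{Dv_j}_{L^\infty(Q_{1/2})}\le c\big(1+\nr u_{L^\infty(Q_2)}+\dn F_{Q_{3/2}}+\dn{Db}_{Q_{3/2}}\big)^m .
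\]
Scaling back gives \eqref{est}.

For $x\in B_{1/4}$ and $r<1/4$, let $y(t)$ be the value at $x$ of the spatial mollification of $U(\cdot,t)$ at scale $r$. Then $|y|\le C$ on $\R_-$. By \eqref{UU} and the gradient bound, $|\D y|\le C/r$ on $(-2^{-2/\alpha},0)$. Lemma \ref{oned}(i) now gives, in $Q_{1/4}$,
\[
|u(x,t)-u(x,s)|\le Cr+C|t-s|^\alpha/r .
\]
The choice $r=|t-s|^{\alpha/2}$ completes the proof. \qed

\section{Gradient continuity}\label{hol}
In this section a regular solution in $B_1\times(-S,0)$ is called \emph{normalized} if $|Dv|\le1$ on the whole of $B_1\times\R_-$.

\subsection{A logarithmic alternative}
We first need a local bound for scalar subsolutions.

\begin{lemma}\label{sub}
Let $\mathbb B$ be a measurable symmetric matrix field with $c_0^{-1}\le\mathbb B\le c_0$, and let $\gamma_0\ge0$ satisfy $\dn{\gamma_0}_{Q_1}\le c_0$. Let $y\in\HH(Q_1)$ be non-negative and bounded, and suppose that
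\begin{equation}\label{subs}
\E(y,\psi)+\int\mathbb BDy\cdot D\psi\le\int\big(\gamma_0^2\psi+\gamma_0|D\psi|\big)
\end{equation}
for all bounded non-negative $\psi\in\HH_c(Q_1)$. Then
\[
\nr y_{L^\infty(Q_{1/2})}\le c(n,\alpha,d,c_0)\big(1+\nr y_{L^d_\omega(B_1)}\big).
\]
\end{lemma}
\begin{proof}
Replacing $y$ by $1+y/(1+\nr y_{L^d_\omega(B_1)})$, we may assume $y\ge1$ and $\nr y_{L^d_\omega(B_1)}\le c$. Take $\beta,r,R,r',\eta$ as in Step 2 of Section \ref{high}, and replace $y$ by zero for $t<-R^{2/\alpha}$. By \eqref{past} and \eqref{tail}, inequality \eqref{subs} still holds in $Q_{r'}$ with $\gamma_0$ replaced by $\gamma_1:=1+\gamma_0+\mathcal T$, and $\dn{\gamma_1}_{Q_{r'}}\le c(R-r)^{-2}$.

We test with $\psi=\eta^2y^{2\beta-1}$ and put $Y:=y^\beta$. By convexity, $\beta\E(y,\psi)\ge\E(Y,\eta^2Y)$. Since $y\ge1$ on the support of $\eta$, Young's inequality and \eqref{comm} give
\[
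\E(\eta Y,\eta Y)+\int|D(\eta Y)|^2\le c\beta^2\int\gamma_1^2(\eta Y)^2+\frac{c\beta^2}{(R-r)^2}\int_{Q_R}Y^2 .
\]
By \eqref{abs}, \eqref{sob} and \eqref{mixed},
\[
\Big(\int_{Q_r}y^{2\beta\chi}\Big)^{1/\chi}\le c\Big(\frac\beta{R-r}\Big)^m\int_{Q_R}y^{2\beta}.
\]
Iterating with $\beta=\chi^i$, we obtain $\nr y_{L^\infty(Q_{1/2})}\le c\nr y_{L^2(Q_1)}\le c$.
\end{proof}

\begin{proposition}\label{alt}
For every $\eps>0$ there are $\rho,\mu\in(0,1/4)$, depending on $\data$ and $\eps$, with the following property. If $v$ is a normalized regular solution in $Q_1$ and $\dn\gamma_{Q_1}\le\mu$, then either
\begin{equation}\label{alt1}
|Dv|\le1-\mu\quad\mbox{a.e. in }Q_\rho,
\end{equation}
or there is $\xi\in\R^{N\times n}$ such that
\begin{equation}\label{alt2}
\frac34\le|\xi|\le1,\qquad\int_{Q_{1/2}}|Dv-\xi|^2\le\eps .
\end{equation}
\end{proposition}
\begin{proof}
We shall choose $\rho$ first, and then $\Lambda:=\log(1/\mu)$ large. Consider the admissible function
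\[
g(s):=\Big(\frac1{1+\mu-\min\{s,1\}}-2\Big)_+,
\]
and put $\ell:=\Phi(Dv)$. The function $g$ vanishes on $[0,1/2]$. Where $s<1$ and $g>0$, it satisfies $g^2\le g'=(g+2)^2\le\mu^{-2}$. On $[0,1]$ we have $0\le(1+\mu-s)^{-1}-sg(s)\le3$. It follows that
\begin{equation}\label{log}
\log\frac1{1+\mu-h}-3\le\ell\le\log\frac{1+\mu}{1+\mu-h}\le2\Lambda .
\end{equation}
Since $g$ is monotone, we also have $\ell\le g(h)$. Together with \eqref{log}, this gives
\begin{equation}\label{log2}
\ell^2\le c\,g(h),\qquad(1-h)\ell\le(1-h)g(h)\le1 .
\end{equation}
If $\ell\le\Lambda/2$ a.e. in $Q_\rho$, then $1+\mu-h\ge e^{-3}\sqrt\mu$ there, and \eqref{alt1} holds for small $\mu$. We may therefore assume that
\begin{equation}\label{big}
\nr\ell_{L^\infty(Q_\rho)}>\Lambda/2 .
\end{equation}

\emph{The logarithmic estimate.} On $\{1/2\le h\le1\}$, the function $a(h)$ is comparable to $1$ and $\tilde\gamma\le\gamma$. Using \eqref{log2} and the fact that $Dh=0$ a.e. on $\{h=1\}$, we get
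\[
|D\ell|^2+\ell^2|D^2v|^2\le c\,\mathcal G .
\]
For $|z|,|z'|\le1$ we have $z\cdot(z-z')\ge\frac12|z-z'|^2-(1-|z|)$. Hence the remainder in Lemma \ref{chain} satisfies
\[
\mathcal B(z',z)\ge\big(\tfrac12g(|z|)|z-z'|^2-3\Lambda\big)_+ .
\]
Take $\psi=\eta^2$ in \eqref{key}, where $\eta$ is a fixed cut-off equal to $1$ on $Q_{1/2}$. The right-hand side is at most $c$, because $\dn\gamma_{Q_1}\le\mu$. The term containing $D\psi$ on the left is absorbed by Young's inequality. For the first term we use \eqref{breg}, whose error is at most $c\Lambda$, together with $K\ge1/c$ on $(0,1)$. The outcome is
\begin{equation}\label{J}
\int_{-2^{-2/\alpha}}^0\mathcal J(t)\,dt\le c\Lambda,
\end{equation}
where
\[
\mathcal J(t):=\int_{B_{1/2}\times\{t\}}\Big[|D\ell|^2+|D(\ell Dv)|^2+\ell^2\int_{-1}^t|Dv(x,t)-Dv(x,s)|^2\,ds\Big]dx .
\]

\emph{A good time slice.} By convexity, $\E(Dv,\psi gDv)\ge\E(\ell,\psi)$ for $\psi\ge0$. Thus \eqref{key} shows that $\ell$ satisfies \eqref{subs}, with $\gamma_0=c\gamma/\mu$, with $\mathbb B=ba\mathbb M$ on $\{h>1/2\}$, and with $\mathbb B$ the identity elsewhere. The function $y(x,t):=\ell(2\rho x,(2\rho)^{2/\alpha}t)$ satisfies an inequality of the same kind, with $c_0$ independent of $\rho$ and $\mu$.

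By Lemma \ref{sub}, \eqref{big} and $y\le2\Lambda$, we have $\nr y_{L^1_\omega(B_1)}\ge\Lambda/c$ when $\Lambda$ is large. The times $t<-S$ contribute at most $c\Lambda S^{-\alpha}$ to this norm. Hence there is $S\equiv S(\data)$ such that
\[
\int_{B_1\times(-S,0)}y\ge\Lambda/c .
\]
Put $I:=(-S(2\rho)^{2/\alpha},0)$, and fix $\rho$ so small that $|I|<2^{-2/\alpha}$ and $4|B_{1/2}||I|\le\eps/2$. Below, $c_\rho$ also depends on $\rho$.

The mean $\bar\ell(t):=(\ell(\cdot,t))_{B_{1/2}}$ satisfies $\int_I\bar\ell\,dt\ge\Lambda/c_\rho$ and $\bar\ell\le2\Lambda$. So $\bar\ell\ge\Lambda/c_\rho$ on a subset of $I$ of measure at least $1/c_\rho$. By \eqref{J}, there is $t_*\in I$ with
\[
\bar\ell(t_*)\ge\Lambda/c_\rho,\qquad\mathcal J(t_*)\le c_\rho\Lambda .
\]

\emph{Conclusion.} At time $t_*$ set $\xi:=(\ell Dv)_{B_{1/2}}/\bar\ell$, so that $|\xi|\le1$. Poincar\'e's inequality gives
\[
\int_{B_{1/2}}\big(|\ell-\bar\ell|^2+|\ell Dv-\bar\ell\xi|^2\big)dx\le c_\rho\Lambda .
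\]
At this time we also have
\begin{gather*}
\bar\ell|Dv-\xi|\le|\ell-\bar\ell|+|\ell Dv-\bar\ell\xi|,\qquad\bar\ell(1-h)\le|\ell-\bar\ell|+1,\\
\bar\ell|Dv(t_*)-Dv(s)|\le2|\ell-\bar\ell|+\ell|Dv(t_*)-Dv(s)| .
\end{gather*}
We square these inequalities, integrate, and divide by $\bar\ell^2$. This yields
\[
(1-|\xi|)^2+\int_{B_{1/2}\times(-1,t_*)}|Dv-\xi|^2\le\frac{c_\rho}\Lambda .
\]
The strip $B_{1/2}\times(t_*,0)$ contributes at most $\eps/2$ to the integral in \eqref{alt2}. So \eqref{alt2} holds once $\Lambda$ is large.
\end{proof}

\subsection{The non-degenerate regime}
We start with the linearized system.

\begin{lemma}\label{lin}
Let $\mathbb A$ be a constant symmetric form on $\R^{N\times n}$ and $\bar b=\bar b(t)$ a measurable function, with $c_0^{-1}\le\mathbb A\le c_0$ and $c_0^{-1}\le\bar b\le c_0$. Let $W\in L^2_\omega(B_{1/2})$ solve
\[
\D W=\bar b(t)\diver(\mathbb ADW)
\]
in the sense of distributions in $B_{1/2}\times\R_-$. Then, for $0<\theta\le1/4$,
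\[
\OO(W;Q_\theta)\le c(n,N,\alpha,c_0)\,\theta\nr W_{L^2_\omega(B_{1/2})}.
\]
\end{lemma}
\begin{proof}
Normalize $\nr W_{L^2_\omega(B_{1/2})}=1$. Mollifying in $x$ and shrinking the ball slightly, we may assume that $W$ is smooth in $x$. All its spatial derivatives then solve the same system and lie in $L^2_\omega$ for each $x$.

Multiply the system by $\zeta^2(x)\omega(t)W$, where $\zeta$ is a spatial cut-off. Lemma \ref{oned}(ii) gives
\[
\int\zeta^2|DW|^2\omega\le c\int(\zeta^2+|D\zeta|^2)|W|^2\omega .
\]
We apply this repeatedly to the derivatives of $W$ and use Sobolev's embedding in $x$. It follows that $\nr{D^kW(x,\cdot)}_{L^2_\omega}\le c(k)$ for all $k\ge0$ and $x\in B_{1/4}$.

Since $|\D D^kW|\le c(k)|D^{k+2}W|$, finitely many applications of Lemma \ref{oned}(i) bound $W$, $DW$ and $D^2W$ in $B_{1/4}\times(-1/2,0)$. One more application bounds the $C^{0,\alpha}$-norm of $W(x,\cdot)$ on $[-1/4,0]$. The oscillation of $W$ on $Q_\theta$ is therefore at most $c(\theta+\theta^2)$.
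\end{proof}

\begin{lemma}\label{exc}
There is $c_1\equiv c_1(\data)$ with the following property. For every $\theta\in(0,1/4]$ there is $\eps_1\equiv\eps_1(\data,\theta)\in(0,1)$ such that, if $v$ is a normalized regular solution in $Q:=B_1\times(-1/\eps_1,0)$ and
\[
\tfrac12\le|\xi|\le1,\qquad0<E\le\eps_1,\qquad\nr{Dv-\xi}_{L^2_\omega(B_1)}\le E,\qquad\dn\gamma_Q\le\eps_1E,
\]
then $\OO(Dv;Q_\theta)\le c_1\theta E$.
\end{lemma}
\begin{proof}
Let $\bar b(t):=(b(\cdot,t))_{B_1}$. Morrey's inequality gives $|b-\bar b|\le c\eps_1E$ in $Q$. For $|z|\le1$ we have
\begin{equation}\label{tay}
|A(z)-A(\xi)|\le c|z-\xi|,\qquad|A(z)-A(\xi)-\partial_zA(\xi)(z-\xi)|\le c|z-\xi|^2 .
\end{equation}
This follows from \eqref{aa} if $|z-\xi|\le1/4$, and from $|A(z)|\le1$ otherwise.

\emph{An energy estimate.} Fix an admissible $g$ with $g=0$ on $[0,1/8]$ and $g=1$ on $[1/4,\infty)$. Put $Z:=g(h)Dv-\xi$, with columns $Z_k$. Then
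\begin{equation}\label{Z}
|Z|\le c|Dv-\xi|,\qquad|Z-(Dv-\xi)|\le c|Dv-\xi|^2,\qquad|DZ|^2\le c\,\mathcal G .
\end{equation}
Let $1\le S\le1/\eps_1-1$, and let $\eta$ be a cut-off for $B_1\times(-S-1,0)$ equal to $1$ on $B_{1/2}\times(-S,0)$. We test \eqref{diff} with $\eta^2Z_k$ and sum over $k$. In this computation $C$ depends on $\data$ and $S$.

For the time term we use \eqref{breg} with the convex function $\Phi(z)-\Phi(\xi)-\xi\cdot(z-\xi)$, which lies between $0$ and $c|z-\xi|^2$. As for every convex function with Lipschitz gradient, its remainder satisfies
\[
\mathcal B(z',z)\ge c^{-1}|\partial_z\Phi(z')-\partial_z\Phi(z)|^2 .
\]
By \eqref{uhl} and \eqref{Z}, the principal term is at least $c^{-1}\int\eta^2|DZ|^2-c\int\eta^2\gamma|DZ|$. In the term containing $D\eta$ we integrate by parts once more:
\begin{align*}
\Big|\int\partial_k[bA(Dv)]\cdot\big(Z_k\otimes D(\eta^2)\big)\Big|&=\Big|\int\big(bA(Dv)-\bar bA(\xi)\big)\cdot\partial_k\big[Z_k\otimes D(\eta^2)\big]\Big|\\
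&\le C\int_{B_1\times(-S-1,0)}(|Dv-\xi|+E)(\eta|DZ|+|Z|).
\end{align*}
The term containing $f$ is at most $C\int\gamma\eta(\eta|DZ|+|Z|)$. Young's inequality now gives
\begin{equation}\label{comp}
\int_{B_{1/2}\times(-S,0)}|DZ|^2+\int_{B_{1/2}}\iint_{-S<s<t<0}|Z(t)-Z(s)|^2K(t-s)\le CE^2 .
\end{equation}

\emph{Blow-up.} The constant $c_1$ is fixed at the end of the proof. Suppose that, for some $\theta$, the assertion fails for $\eps_1=1/i$ for every $i\ge2$. Denote the corresponding objects by $v_i,A_i,\bar b_i,\xi_i,E_i,Z^i$. Along a subsequence,
\[
W^i:=\frac{Dv_i-\xi_i}{E_i}\rightharpoonup W\ \mbox{ in }L^2_\omega(B_1),\qquad\partial_zA_i(\xi_i)\to\mathbb A,\qquad\bar b_i\overset{*}{\rightharpoonup}\bar b\ \mbox{ in }L^\infty_{\loc}.
\]
By \eqref{Z} and \eqref{comp}, $Z^i/E_i$ is bounded in $H^{\alpha/2}(B_{1/2}\times(-S,0))$ for every $S$, and $Z^i/E_i-W^i\to0$ in $L^1$ there. Consequently, on each of these cylinders,
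\[
Z^i/E_i\to W\ \mbox{ in }L^2,\qquad W^i\to W\ \mbox{ in }L^1 .
\]
Test \eqref{wf} with $\partial_k\varphi$, where $\varphi\in C_c^\infty(B_{1/2}\times\R_-)$, and divide by $E_i$. By \eqref{tay} and $|\D^*\varphi|\le C\omega$, we can pass to the limit and obtain
\[
\int W_k\cdot\D^*\varphi=\int\bar b\,\mathbb AW\cdot D\partial_k\varphi .
\]
Since $W$ is curl-free in $x$, each column $W_k$ solves the system in Lemma \ref{lin}. Hence $\OO(W;Q_\theta)\le c\theta$.

Put $\xi_i':=\xi_i+E_i(W)_{Q_\theta}$, so that $3/8\le|\xi_i'|\le2$ for large $i$. Distinguishing the cases $|Dv_i|\ge1/4$ and $|Dv_i|<1/4$, we see that
\[
|Dv_i-\xi_i'|\le c\big|g(|Dv_i|)Dv_i-\xi_i'\big|=cE_i\big|Z^i/E_i-(W)_{Q_\theta}\big| .
\]
Therefore $\limsup_i\OO(Dv_i;Q_\theta)/E_i\le c\theta$, with $c\equiv c(\data)$. This is a contradiction if $c_1>c$.
\end{proof}

The hypothesis of Lemma \ref{exc} involves the whole past, while its conclusion concerns a single cylinder. To iterate it, we move the center in time.

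\begin{proposition}\label{flat}
Let $\sigma:=(1-n/d)/2$. There is $\eps\equiv\eps(\data)>0$ with the following property. If $v$ is a normalized regular solution in $Q_1$ with $\dn\gamma_{Q_1}\le1$, and \eqref{alt2} holds, then
\begin{equation}\label{dec}
\OO(Dv;Q_r)\le cr^\sigma\qquad\mbox{for all }0<r\le1 .
\end{equation}
\end{proposition}
\begin{proof}
Let $r_j:=2^{-j}$, $T_j:=r_j^{1/\alpha}$ and $\xi_j(t):=(Dv)_{Q_{r_j}(0,t)}$. We shall choose integers $k\ge2$ and $j_0$, and then $\eps$, so that for every $j\ge j_0$
\begin{equation}\label{ind}
\OO(Dv;Q_{r_j}(0,t))\le r_j^\sigma\qquad\mbox{for all }t\in[-T_j,0].
\end{equation}
Taking $t=0$ then gives \eqref{dec}.

If $j_0$ is large, all these cylinders lie in $Q_{1/2}$. Once $k$ and $j_0$ are fixed, we take $\eps$ so small that \eqref{ind} holds for $j_0\le j<2j_0+k$ and that $|\xi_{j_0}(t)|\ge5/8$ on $[-T_{j_0},0]$.

Let $J\ge2j_0+k$, and assume \eqref{ind} for all indices from $j_0$ to $J-1$. Put $j:=J-k$. For $j_0\le i\le j$ and $t\in[-T_j,0]$, summation over dyadic scales gives
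\begin{equation}\label{means}
|\xi_j(t)-\xi_i(t)|\le cr_i^\sigma .
\end{equation}
In particular $|\xi_j(t)|\ge1/2$ if $j_0$ is large.

Let now $t,t'\in[-T_j,0]$ with $|t-t'|\le T_j/2$. Let $i\le j$ be the largest integer such that $r_i^{2/\alpha}\ge2|t-t'|$. Then $i\ge\lfloor j/2\rfloor\ge j_0$. The cylinders $Q_{r_i}(0,t)$ and $Q_{r_i}(0,t')$ share at least half of their measure, so $|\xi_i(t)-\xi_i(t')|\le cr_i^\sigma$. With \eqref{means} this gives
\begin{equation}\label{means2}
|\xi_j(t)-\xi_j(t')|\le c\big(r_j+|t-t'|^{\alpha/2}\big)^\sigma .
\end{equation}

Fix $t\in[-T_J,0]\subset[-T_j/2,0]$, and let $\tilde v$ be the rescaling \eqref{scal} of $v$ with center $(0,t)$ and radius $r_j$. For an integer $l\ge0$, the slab $B_1\times(-l-1,-l)$ corresponds to $Q_{r_j}(0,t-lr_j^{2/\alpha})$. If $l\le r_j^{-1/\alpha}/2$, we estimate its contribution by \eqref{ind} and \eqref{means2}. For larger $l$ we use $|Dv|\le1$. Since $\sigma<1/2$,
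\[
\nr{D\tilde v-\xi_j(t)}^2_{L^2_\omega(B_1)}\le cr_j^{2\sigma}\sum_{l\ge0}(1+l)^{\alpha\sigma-1-\alpha}+cr_j\le c_2^2r_j^{2\sigma},
\]
where $c_2\equiv c_2(\data)\ge1$ does not depend on $k$ or $j_0$.

Choose $k$ so that $\theta:=2^{-k}$ satisfies $c_1c_2\theta^{1-\sigma}\le1$. This determines $\eps_1$ in Lemma \ref{exc}. The data of $\tilde v$ satisfy $\dn\gamma\le r_j^{2\sigma}$. Hence, if $j_0$ is large, all the hypotheses of that lemma hold with $E:=c_2r_j^\sigma$. We conclude that
\[
\OO(Dv;Q_{r_J}(0,t))\le c_1c_2\theta r_j^\sigma\le r_J^\sigma,
\]
which is \eqref{ind} for the index $J$.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}
Fix $\eps$ as in Proposition \ref{flat}, and then $\rho,\mu$ as in Proposition \ref{alt}. Let $\mathcal N$ be the class of normalized regular solutions in $Q_1$ with $\dn\gamma_{Q_1}\le\mu$. Every element of $\mathcal N$ satisfies \eqref{alt1} or \eqref{dec}.

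\subsubsection*{Step 1: Intrinsic rescaling}
Let $\delta,\lambda>0$ and $\tau:=(\lambda^2/a(\delta))^{1/\alpha}$. If $v$ is a regular solution, then so is
\begin{equation}\label{intr}
(x,t)\mapsto\frac{v(\lambda x,\tau t)}{\delta\lambda},
\end{equation}
with the data
\[
\frac{a(\delta\,\cdot)}{a(\delta)},\qquad b(\lambda x,\tau t),\qquad\frac{\lambda f(\lambda x,\tau t)}{\delta a(\delta)} .
\]
The constants in \eqref{aa} are unchanged.

Suppose that $v\in\mathcal N$ satisfies \eqref{alt1}, and put $\delta:=1-\mu$. For $t<-\rho^{2/\alpha}$, replace $v(\cdot,t)$ by its mean over $B_1$. The new map $\hat v$ satisfies $|D\hat v|\le\delta$ in $B_\rho\times\R_-$, and $|v-\hat v|\le2$. By \eqref{past}, $\hat v$ is a regular solution in $Q_{\rho/2}$, with a right-hand side that differs from $f$ by at most $c\rho^{-2}$.

We apply \eqref{intr} to $\hat v$. The number $a(\delta)$ is comparable to $1$, and the new data satisfy $\dn\gamma_{Q_1}\le c\lambda^{1-n/d}\rho^{-2}$. We can therefore fix $\lambda\equiv\lambda(\data)\le\rho/2$ so small that $\lambda^4\le\tau^\alpha\le(\rho/2)^2$ and the rescaled map belongs to $\mathcal N$ again.

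\subsubsection*{Step 2: Decay of the excess}
Starting from $v\in\mathcal N$, we repeat Step 1 as long as \eqref{alt1} holds. This produces $J\in\{0,1,\dots,\infty\}$ and maps $v^j\in\mathcal N$, for finite $j\le J$, such that
\[
Dv^j(x,t)=\delta^{-j}Dv(\lambda^jx,\tau_jt)\ \mbox{ in }Q_1,\qquad\lambda^{4j/\alpha}\le\tau_j\le1 .
\]
If $J<\infty$, then $v^J$ satisfies \eqref{dec}. In all cases $|Dv|\le\delta^j$ in $Q_{\lambda^{2j}}$ for $j\le J$.

Put $m_0:=2(n+2/\alpha+2\sigma)/\sigma$, and let $0<r\le1$. If $r\ge\lambda^{m_0J}$, which includes the case $J=\infty$, take $j:=\lfloor\log r/(m_0\log\lambda)\rfloor\le J$. Then
\[
\OO(Dv;Q_r)\le\delta^j\le c\,r^{\log\delta/(m_0\log\lambda)} .
\]
If $r<\lambda^{m_0J}$, put $R:=r\lambda^{-2J}\le1$. The image of $Q_R$ under $(x,t)\mapsto(\lambda^Jx,\tau_Jt)$ contains $Q_r$ and is contained in $Q_R$. Hence
\[
\OO(Dv;Q_r)\le\Big(\frac{|Q_R|}{|Q_r|}\Big)^{1/2}\OO(Dv^J;Q_R)\le c\lambda^{-J(n+2/\alpha+2\sigma)}r^\sigma\le cr^{\sigma/2}.
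\]
Thus there is $\sigma_0\equiv\sigma_0(\data)\in(0,1)$ such that
\begin{equation}\label{camp}
\OO(Dv;Q_r)\le cr^{\sigma_0}\qquad\mbox{for all }v\in\mathcal N,\ 0<r\le1 .
\end{equation}

\subsubsection*{Step 3: Conclusion}
We return to the setting of Section \ref{app} and to the maps $v_j$ of Proposition \ref{p3}. By Proposition \ref{p2}, there is $M_1\ge1$ such that $|Dv_j|\le M_1$ in $Q_{1/2}$ for all $j$.

Let $(x_0,t_0)\in Q_{1/4}$, so that $Q_{1/4}(x_0,t_0)\subset Q_{1/2}$. Replace $v_j$ by zero for $t<t_0-4^{-2/\alpha}$. By \eqref{past}, we obtain regular solutions in $Q_{1/8}(x_0,t_0)$ whose data have $\dn\gamma$ bounded independently of $j$ and of the center. Apply \eqref{intr} around $(x_0,t_0)$, with $\delta=M_1$ and with a small $\lambda$ independent of $j$ and of the center. The resulting maps belong to $\mathcal N$.

Since $M_1^{p-2}\le a_j(M_1)\le M_1^{q-2}$, this change of variables distorts the cylinders by bounded factors. So \eqref{camp} gives $C,r_*>0$, independent of $j$ and of the center, such that
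\[
\OO(Dv_j;Q_r(x_0,t_0))\le Cr^{\sigma_0}\qquad\mbox{for }0<r\le r_* .
\]
As $Dv_j\rightharpoonup Du$ in $L^2(Q_{1/2})$, the same bound holds for $Du$. Campanato's characterization of H\"older continuity for anisotropic cylinders \cite{dp} now gives
\[
|Du(x,t)-Du(x',t')|\le C\big(|x-x'|+|t-t'|^{\alpha/2}\big)^{\sigma_0}
\]
locally in $Q_{1/4}$. Every point of $\Omega_T$ is interior to such a cylinder before the rescaling \eqref{scal}. This proves Theorem \ref{t2}. \qed

\end{document}
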